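\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage{hyperref}

\newcommand{\Z}{\mathds{Z}}
\newcommand{\E}{\mathds{E}}
\newcommand{\PP}{\mathds{P}}
\newcommand{\one}{\mathds{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\bt}{\overline{\tau}}
\newcommand{\bT}{\overline{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

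\begin{document}
\allowdisplaybreaks
\title[Localization on critical long-range percolation]{Anderson localization at all energies on the one-dimensional critical long-range percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the critical long-range percolation on $\Z$, in which neighbouring sites are always joined and distant sites $x,y$ are joined with probability asymptotic to $\beta|x-y|^{-2}$. Its effective resistance grows polynomially for every $\beta>0$. The scaling theory of localization then predicts that arbitrarily weak disorder stops all wave transport on this graph. We prove this prediction. For every $\beta>0$ and every i.i.d.\ potential with a bounded density of bounded support, the Anderson model has pure point spectrum. On every bounded energy interval it is dynamically localized, with exponential decay in the graph distance. The generator of the random walk with i.i.d.\ masses also has pure point spectrum. The proof converts a lower bound on the classical resistance into an upper bound on quantum transmission.
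\end{abstract}
\maketitle

\section{Introduction}

Fix $\beta>0$ and form a random graph on $\Z$ as follows. Nearest neighbours are always joined. Each pair $\langle x,y\rangle$ with $|x-y|>1$ is joined by a \emph{long edge}, independently, with probability
\[
p_{xy}=1-\exp\left\{-\beta\int_x^{x+1}\int_y^{y+1}\frac{\dd u\,\dd v}{|u-v|^2}\right\}.
\]
This is the critical long-range percolation, or $\beta$-LRP. We call a pair \emph{open} if it is an edge, we put $p_{xy}=1$ for $|x-y|=1$, and we write $d(x,y)$ for the graph distance.

Let $R$ be the effective resistance with unit conductances. Ding, Fan and Huang \cite{DFH24} proved that $R(0,[-N,N]^c)$ is at least a power of $N$ with high probability, however large $\beta$ is. In \cite[Corollary 1.2]{DFH25} they found $\delta\in(0,1)$ and $q>0$, depending on $\beta$, such that $\PP[R(0,[-N,N]^c)\ge\varepsilon N^\delta]\ge1-\varepsilon^q$ for all $N$ and all small $\varepsilon$. In particular,
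\begin{equation}\label{res}
\PP\left[R(0,[-N,N]^c)\ge N^{\delta/2}\right]\ge1-N^{-q\delta/2}\quad\text{for all large }N.
\end{equation}
Thus classical conduction is poor for every $\beta$, and the spectral dimension is $2/(1+\delta)<2$ \cite{FH25}.

According to the scaling theory of localization \cite{AALR79}, a disordered medium whose classical resistance grows like a power of its size should not transport waves at all. Our purpose is to prove this for the $\beta$-LRP. Let $\rho$ be a bounded probability density with bounded support, and let $(V_x)_{x\in\Z}$ be i.i.d.\ with density $\rho$ and independent of the graph. The Anderson model is the operator on $\ell^2(\Z)$ given by
\[
H=-\Delta+V,\qquad(-\Delta\psi)(x)=\sum_{y\sim x}\big(\psi(x)-\psi(y)\big).
\]
It is essentially self-adjoint on finitely supported functions \cite{KL12}. For an interval $\cW$ of energies, its \emph{eigenfunction correlator} is
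\[
\cQ(x,y;\cW)=\sup\left\{|\langle\delta_x,f(H)\delta_y\rangle|:\ f\text{ Borel},\ |f|\le\one_\cW\right\}.
\]

\begin{theorem}\label{main}
For any $\beta>0$, any $\rho$ as above and any bounded interval $\cW$, there exist $c,C>0$ {\rm(}depending only on $\beta$, $\rho$ and $\cW${\rm)} such that for all $x,y\in\Z$,
\begin{equation}\label{maineq}
\E\left[\e^{c\,d(x,y)}\,\cQ(x,y;\cW)\right]\le\frac{C}{(1+|x-y|)^2}.
\end{equation}
In particular, almost surely $H$ has pure point spectrum, with an orthonormal basis of eigenfunctions that decay exponentially in the graph distance, and
\[
\sum_{y\in\Z}\e^{c\,d(x,y)}\sup_{t\in\mathds{R}}\left|\langle\delta_y,\e^{-\ii tH}\one_\cW(H)\delta_x\rangle\right|<\infty\quad\text{for all }x\in\Z.
\]
\end{theorem}

The support of $\rho$ may be arbitrarily short, and no continuity of $\rho$ is required. The right-hand side of \eqref{maineq} is of the order of the probability that $x$ and $y$ are neighbours in the graph.

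Our second result concerns the random walk. Let $(\m_x)_{x\in\Z}$ be i.i.d., independent of the graph, with a bounded density supported in a compact subset of $(0,\infty)$. The walk that leaves $x$ along each edge at rate $1/\m_x$ has generator $\m^{-1}\Delta$. The same operator describes the vibrations of masses $\m_x$ coupled by unit springs. Up to sign, it is unitarily equivalent to $H^{\m}=\m^{-1/2}(-\Delta)\m^{-1/2}$.

\begin{theorem}\label{walk}
For any $\beta>0$, the conclusions of Theorem \ref{main} hold for $H^{\m}$, with $\cW$ any compact subinterval of $(0,\infty)$.
\end{theorem}

Both theorems use the existence of a density. We make no claim about $-\Delta$ itself.

\subsection{Related work}

Berger \cite{B02} showed that one-dimensional LRP with connection probability of order $|x-y|^{-s}$ is recurrent for $s\ge2$, and that its infinite cluster is transient for $1<s<2$. The $\beta$-LRP is thus the borderline recurrent case. Polynomial growth of its resistance was established in \cite{DFH24,DFH25}, and heat kernel bounds followed in \cite{FH25}. For random Schr\"odinger operators on LRP graphs, the integrated density of states was studied in \cite{ASV12}. We know of no earlier proof of weak-disorder localization on the $\beta$-LRP for all $\beta$.

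The prediction that all states are localized below spectral dimension two goes back to \cite{AALR79} and, for vibrations of fractals, to \cite{AO82,RT83}. Localization at all energies is classical on the line \cite{GMP77,KS80} and on strips \cite{KLS90}, where transfer matrices of a fixed size are available. The $\beta$-LRP has no such structure. Its degrees are unbounded, about $2\beta\log N$ edges leave an interval of length $N$, and for $\beta>1$ a long interval typically has no cut-edge away from its ends. On more general graphs, the standard methods \cite{FS83,AM93,ASFH01} are applied at strong disorder or near spectral edges; see \cite{SWZ26} for a recent result on graphs with Ahlfors regular volume growth. Results at all disorder strengths have recently been announced for $\Z^2$ with a uniform potential \cite{O26} and for $\Z$ with power-law hopping \cite{JS26}. Neither is used here.

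Several ideas below are borrowed. The fractional moment inequalities in Sections \ref{sec-fm} and \ref{sec-path} are variants of those in \cite{AM93,ASFH01}, and the passage to the correlator follows \cite{A94}; see also \cite{AW15}. That averaging over Cauchy disorder produces absorption is the principle of Lloyd's model \cite{L69}. First-passage percolation was related to resistance in \cite{LPP99}. Decay governed by a classical resistance is familiar for spin systems \cite{MS77} and for the $H^{2|2}$ model \cite{KP21}, whose similarity with Lloyd's model is discussed in \cite{S26}.

\subsection{Outline of the proof of Theorem \ref{main}}

Fix an energy $E$. A positive density of short intervals is attached to the rest of the graph by just two edges. Such an interval acts on a wave through a $2\times2$ unitary matrix $U$. In Section \ref{sec-cell} we select a random family of them, the \emph{active cells}, for which the law of $U$ is exactly invariant under multiplication by a phase. The Green function is holomorphic in $U$, so averaging over $U$ amounts to setting $U=0$. This turns the cell into a perfect absorber. Doing so for all active cells defines the \emph{absorbing model}.

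Section \ref{sec-path} shows that a small power of decay for the Green function, at a single large scale, implies exponential decay. The reason is that an interval has only logarithmically many boundary edges. We use this criterion twice. In the absorbing model, the required power comes from conservation of flux (Section \ref{sec-abs}).

The main step is in Section \ref{sec-ohm}. We inject a wave at a site $u$ and restore the active cells one at a time. The flux $T$ that is not reflected to $u$ is a bounded supermartingale. Restoring a cell that absorbs flux $\Phi$ lowers the mean of $T$ by at least $c\Phi^2$. By the decay in the absorbing model, almost all of $T$ is absorbed next to the restored region. We let this region grow by first-passage percolation, with passage times given by the classical voltage drops. The Cauchy--Schwarz inequality then bounds the flux reaching a distant site by $R^{-1/2}$, up to a small loss. By \eqref{res} this is a negative power of the distance, so the criterion applies to $H$. Section \ref{sec-proof} completes the proofs.

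\bigskip

{\bf Notational conventions.} Intervals of sites are subsets of $\Z$. For $\Lambda\subset\Z$, let $\partial\Lambda$ be the set of edges with exactly one endpoint in $\Lambda$. If $I$ is an interval of length $L\ge2$, then $|\partial I|$ is a sum of independent Bernoulli variables with mean at most $C\log L$, so
\begin{equation}\label{bdry}
\E|\partial I|^3\le C\log^3L.
\end{equation}
The restriction of an operator $K$ to $\Lambda$ is $K_\Lambda=\one_\Lambda K\one_\Lambda$. We set $v_-=\min\supp\rho$, fix $b\ge1$ with $\supp\rho\subset[-b,b]$, and from now on put $s=1/8$. Constants $c,C>0$ may change from line to line, and may depend on $\beta$, $\rho$ and $E$ unless stated otherwise.

\section{Active cells and associated estimates}\label{sec-cell}

\subsection{Active cells}

Fix $E>v_-$. A \emph{gadget} of length $n$ is a graph on $\{1,\dots,n\}$ containing all edges $\langle j,j+1\rangle$, together with a potential $(v_1,\dots,v_n)$. We attach two \emph{terminals} $0$ and $n+1$ by the edges $\langle0,1\rangle$ and $\langle n,n+1\rangle$. Restrict the operator $-\Delta+v-E$ of this enlarged graph to $\{1,\dots,n\}$. If the restriction is invertible, let $\Sigma$ be the real symmetric $2\times2$ matrix formed by the entries of its inverse with indices $1$ and $n$. A solution $\psi$ of the eigenvalue equation inside the gadget satisfies
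\begin{equation}\label{sigma}
\begin{pmatrix}\psi_1\\\psi_n\end{pmatrix}=\Sigma\begin{pmatrix}\psi_0\\\psi_{n+1}\end{pmatrix},
\qquad\text{equivalently}\qquad
\begin{pmatrix}\psi_1-\ii\psi_0\\\psi_n-\ii\psi_{n+1}\end{pmatrix}=U\begin{pmatrix}\psi_1+\ii\psi_0\\\psi_n+\ii\psi_{n+1}\end{pmatrix}.
\end{equation}
Here $U=(\Sigma-\ii)(\Sigma+\ii)^{-1}$ is symmetric and unitary, and
\begin{equation}\label{cayley}
\Sigma=\ii+2\ii U(1-U)^{-1}.
\end{equation}
The \emph{random gadget} of length $n$ is the $\beta$-LRP on $\{1,\dots,n\}$ with the potential $V$.

\begin{proposition}\label{gadget}
There exist $n\ge1$, $\varepsilon>0$ and a probability measure $\nu$ on symmetric unitary $2\times2$ matrices with the following properties.
\begin{itemize}
\item[(1)] The law $\mu$ of $U$ for the random gadget of length $n$ satisfies $\mu\ge2\varepsilon\nu$.
\item[(2)] The measure $\nu$ is invariant under $U\mapsto\zeta U$ whenever $|\zeta|=1$.
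\item[(3)] $\int|\alpha^{\mathsf T}U\alpha|^2\,\dd\nu(U)\ge c|\alpha|^4$ for all $\alpha\in\mathds{C}^2$.
\end{itemize}
\end{proposition}

The proof uses transfer matrices. If $\Sigma_{12}\ne0$, then by \eqref{sigma} the map $(\psi_1,\psi_0)\mapsto(\psi_{n+1},\psi_n)$ is given by
\begin{equation}\label{transfer}
M=\frac1{\Sigma_{12}}\begin{pmatrix}1&-\Sigma_{11}\\\Sigma_{22}&-\det\Sigma\end{pmatrix}\in\mathrm{SL}_2(\mathds{R}).
\end{equation}
The matrix $M$ determines $U$, and placing gadgets end to end multiplies their transfer matrices.

\begin{lemma}\label{elliptic}
Some gadget with potential in $\supp\rho$ has a transfer matrix that is conjugate to a rotation of infinite order.
\end{lemma}

\begin{proof}
The set $\supp\rho\cap(-\infty,E)$ is uncountable, so it contains a point $v$ for which $\lambda=E-v$ is transcendental. For any gadget with constant potential $v$, the matrix $\Sigma$ is then defined and $\Sigma_{11}\neq0$. We first find such a gadget with $|\tr M|<2$. If $\lambda<4$, a single site will do, since then $\tr M=2-\lambda$.

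Suppose $\lambda>4$. Write $\lambda=r+2-2\cos k$ with an integer $r\ge2$ and $k\in(0,\pi)$. Then $k/\pi$ is irrational. Consider the Cartesian product of the complete graph on $r$ vertices with the path on $j$ vertices, where $j$ is even. It has a Hamiltonian path that visits the $j$ layers in order, and starts and ends at the same vertex of the complete graph. Numbering the vertices along it gives a gadget.

Let $F$ be the $2\times2$ matrix of entries of $(-\Delta-\lambda)^{-1}$ at the two ends, for the gadget without terminals. Then $\Sigma=F(1+F)^{-1}$, so \eqref{transfer} gives $\tr M=(1+\tr F)/F_{12}$. Separating variables,
\[
F=r^{-1}F^{\circ}(\lambda)+(1-r^{-1})F^{\circ}(\lambda-r),
\]
where $F^\circ$ is the corresponding matrix for the path. As $j\to\infty$, the matrix $F^\circ(\lambda)$ converges to a diagonal matrix, because $\lambda>4$. At the energy $\lambda-r=2-2\cos k$ we have
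\[
F^\circ_{12}=\frac{-1}{2\tan(k/2)\sin jk},\qquad F^\circ_{11}=F^\circ_{22}=F^\circ_{12}\big(\cos jk+\tan(k/2)\sin jk\big).
\]
In particular $|F^\circ_{12}(\lambda-r)|$ is bounded below. Hence $\tr M=2\cos jk+c_*\sin jk+o(1)$ for a real constant $c_*$. The even multiples of $k$ are dense modulo $2\pi$, so $|\tr M|<2$ for some $j$.

Adding $t$ to $v_1$ changes $\tr M$ by $t\Sigma_{11}/\Sigma_{12}$. Thus $\tr M$ is a non-constant rational function of the potential, and it avoids any given countable set $\rho^{\otimes n}$-almost surely. A small change of the potential within $\supp\rho$ therefore makes the rotation angle an irrational multiple of $\pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gadget}]
Let $\mu_n$ be the law of $M$ for the random gadget of length $n$, restricted to the event that $M$ is defined. With positive probability no long edge joins the first $n$ sites to the next $n'$ sites, so $\mu_{n+n'}\ge c(n,n')\,\mu_{n'}*\mu_n$. Let $O_n$ be the open set of matrices having a neighbourhood on which $\mu_n$ dominates a positive multiple of Haar measure. Then
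\begin{equation}\label{semi}
O_{n'}O_n\subset(\supp\mu_{n'})\,O_n\subset O_{n+n'}.
\end{equation}

A path of three sites, with $t_j=2+v_j-E$, has transfer matrix
\[
\begin{pmatrix}t_1t_2t_3-t_1-t_3&1-t_2t_3\\t_1t_2-1&-t_2\end{pmatrix}.
\]
This is a local diffeomorphism of $\{t_2\ne0\}$ into $\mathrm{SL}_2(\mathds{R})$. So $\mu_3$ dominates a non-zero measure with a bounded, compactly supported density. The convolution of two such densities is continuous, and hence $O_6\ne\varnothing$.

Take $M_1\in O_6$, and let $M_0$ be the matrix from Lemma \ref{elliptic}. The positive powers of $M_0$ are dense in a connected group containing $\pm1$. Hence $|\tr(M_0^jM_1)|<2$ for some $j$. By \eqref{semi}, some $O_n$ meets $\{|\tr M|<2\}$. Being open, it contains an element of finite order. By \eqref{semi} again, some $O_{n'}$ contains the identity. The powers of a neighbourhood of the identity increase to the whole connected group. So for some $n$ the set $O_n$ contains the compact set $\{\|M\|\le2\}$, and on that set $\mu_n$ dominates a positive multiple of Haar measure.

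Let $\nu$ be the law of $U$ when $M$ has the normalized Haar measure on $\{\|M\|\le2\}$. Then (1) holds. This law of $M$ is invariant under left and right multiplication by rotations. By \eqref{sigma}, it follows that $\nu$ is invariant under $U\mapsto\Theta U\Theta$ for every diagonal unitary $\Theta$. This gives (2). Averaging over $\Theta$ and using $|U_{11}|=|U_{22}|$, we get
\[
\int|\alpha^{\mathsf T}U\alpha|^2\dd\nu=\big(|\alpha_1|^4+|\alpha_2|^4\big)\int|U_{11}|^2\dd\nu+4|\alpha_1\alpha_2|^2\int|U_{12}|^2\dd\nu .
\]
If $U_{11}=0$, then \eqref{sigma} shows that $M$ is an isometry, which has probability zero. This proves (3).
\end{proof}

Put $n_0=n+2$ with $n$ from Proposition \ref{gadget}. The \emph{cells} are the intervals $[jn_0,(j+1)n_0)$, $j\in\Z$. The two end sites of a cell are its terminals, and the other $n$ sites form its \emph{core}.

\begin{definition}
A cell $J$ is \emph{isolated} if no long edge joins its core to a site outside its core. The core is then a gadget, with matrices $\Sigma_J$ and $U_J$. Given the graph and $V$, each isolated cell $J$ is declared \emph{active}, independently, with probability $\varepsilon\frac{\dd\nu}{\dd\mu}(U_J)\le\frac12$.
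\end{definition}

We treat two models together. Each consists of an environment $\xi$, a set of sites $\Z_\xi$, and an operator $K$ on $\Z_\xi$.
\begin{itemize}
\item In the \emph{true model}, $\xi$ is the graph, $\Z_\xi=\Z$ and $K=H-E$. Here $E$ may be any real number, and by convention the cells are single sites.
\item In the \emph{absorbing model}, $\xi$ records the set of active cells and all edges except the long edges inside active cores. The set $\Z_\xi$ is the complement of the active cores. The operator $K$ is $(H-E)_{\Z_\xi}$ with $-\ii$ added on the diagonal at both terminals of every active cell.
\end{itemize}
Write $\E_\xi$ for the expectation given $\xi$. In the absorbing model, given $\xi$, the matrices $U_J$ of the active cells are i.i.d.\ with law $\nu$ and independent of $(V_x)_{x\in\Z_\xi}$. In both models, given $\xi$, the potentials in different cells are independent. Within a cell, the potentials on $\Z_\xi$ have a density between $1/2$ and $2$ with respect to the product law. Consequently,
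\begin{equation}\label{dens}
\text{any $j$ of the $(V_x)_{x\in\Z_\xi}$ have joint density at most $C^j$, given $\xi$ and the others.}
\end{equation}

For a finite union of cells $\Lambda$, let $G_\Lambda$ be the inverse of $K_{\Lambda\cap\Z_\xi}$, which exists almost surely. Extend it by zero to $\Z\times\Z$, and set
\[
\tau_\Lambda(x,y)=\E_\xi|G_\Lambda(x,y)|^s,\qquad\bt_\Lambda(x,y)=\E\,\tau_\Lambda(x,y).
\]
Both are symmetric in $x$ and $y$.

\subsection{Fractional moments}\label{sec-fm}

Given $\xi$, call a matrix indexed by a finite subset of $\Z_\xi$ \emph{dissipative} if it has the form $K_0+V$, where $K_0$ is complex symmetric, does not depend on $V$, and satisfies $\im K_0\le0$. We often use the following fact, obtained by taking imaginary parts in $\langle\psi,K\psi\rangle$:
\begin{equation}\label{contr}
\text{if $K$ is invertible and $\im K\le-\one_Y$, then }\|\one_YK^{-1}\one_Y\|\le1.
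\end{equation}

Let $P$ be a polynomial in $j$ of the potentials that is affine in each of them, and let $\|P\|$ be the largest modulus of its coefficients. Integrating over these $j$ variables only, we have
\begin{equation}\label{poly}
|P|\le C^j\|P\|\ \text{ on }\{|V_x|\le b\},\qquad\E_\xi|P|^{-1/2}\le C^j\|P\|^{-1/2}.
\end{equation}
For the second bound, use \eqref{dens} to pass to Lebesgue measure. Then apply $\int_{-b}^b|P_0+tP_1|^{-1/2}\dd t\le C\max(|P_0|,|P_1|)^{-1/2}$ to one variable at a time, keeping the part that contains the largest coefficient.

\begin{lemma}\label{fm}
Let $G$ be the inverse of a dissipative matrix $K$.
\begin{itemize}
\item[(1)] $\E_\xi\left[|G(x,y)|^{1/2}\mid V_z,\ z\ne x,y\right]\le C$.
\item[(2)] If $f$ is a product of at most two entries of inverses of dissipative matrices, then $\E_\xi|f\,G(x,y)|^s\le C\,\E_\xi|f|^s$.
\item[(3)] If $K'=K-W$ is also dissipative, with inverse $G'$, then
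\[
\E_\xi|G'(x,y)|^s\le\E_\xi|G(x,y)|^s+C\sum_{u,w}|W_{uw}|^s\,\E_\xi|G(x,u)|^s.
\]
\end{itemize}
The constants depend only on $b$ and $\|\rho\|_\infty$.
\end{lemma}

\begin{proof}
In (1) and (2), condition on all potentials other than $V_x$ and $V_y$. By Cramer's rule, $G(x,y)=A/P$, where $P=\det K$ and the cofactor $A$ does not involve $V_x$ or $V_y$. Evaluating at $V_x=V_y=-\ii$ and using \eqref{contr}, we get $|A|\le4\|P\|$. (If the matrix is singular there, subtract $\ii\eta$ and let $\eta\downarrow0$.) Now (1) follows from \eqref{poly}.

For (2), write $f=A_1A_2/(P_1P_2)$ by Cramer's rule and put $\varkappa=\|A_1\|\|A_2\|/(\|P_1\|\|P_2\|)$. Since $3s\le1/2$, H\"older's inequality, (1) and \eqref{poly} bound the conditional mean of $|fG(x,y)|^s$ by $C\varkappa^s$. If $\varkappa>0$, they also bound the conditional mean of $|f|^{-s}$ by $C\varkappa^{-s}$. By Jensen's inequality, the conditional mean of $|f|^s$ is then at least $c\varkappa^s$.

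Part (3) follows from (2) and $G'=G+GWG'$.
\end{proof}

For a finite set $F$ of pairs, write $\bt^F_\Lambda=\E[\tau_\Lambda\mid\text{all pairs in $F$ are open}]$.

\begin{lemma}\label{palm}
Suppose that $e=\langle u,w\rangle\notin F$, and that each pair in $F\cup\{e\}$ has its endpoints in different cells. Then
\[
\bt^{F\cup\{e\}}_\Lambda(x,y)\le C\left[\bt^F_\Lambda(x,y)+\bt^F_\Lambda(x,u)+\bt^F_\Lambda(x,w)\right],
\]
where $C$ depends only on $\beta$, $b$ and $\|\rho\|_\infty$.
\end{lemma}

\begin{proof}
We may assume that $e$ is long. Sample $\xi$ given that $F\cup\{e\}$ is open. Let $\xi'$ be obtained by deleting $e$ and keeping the same active cells. We have $1-p_e\ge c$. Deleting $e$ isolates at most two more cells, and each of these is inactive with probability at least $1/2$, whatever its contents. So the law of $\xi'$ is at most $C$ times the law of $\xi$ given that $F$ is open.

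The conditional laws of $V$ given $\xi$ and given $\xi'$ differ by a density at most $4$. The two operators differ by a matrix supported on $\{u,w\}^2$, with entries of modulus at most $1$. The claim now follows from Lemma \ref{fm} (3).
\end{proof}

\section{From polynomial to exponential decay}\label{sec-path}

Let $L$ be a multiple of the cell length. The \emph{blocks} are the intervals $[jL,(j+1)L)$, $j\in\Z$. The \emph{block graph} $\cB_L$ joins two blocks if some edge joins them. By the scale invariance of the integral defining $p_{xy}$, it is again a $\beta$-LRP. Let $d_L(x,y)$ be the distance in $\cB_L$ between the blocks of $x$ and $y$.

\begin{definition}
For $\kappa\in(0,1)$, we say that $L$ is \emph{$\kappa$-good} if
\[
\bt_{[0,L)}(u,v)\le L^{-\kappa}\quad\text{for all $u,v\in[0,L)$ with }|u-v|\ge L^{1-\kappa}.
\]
\end{definition}

\begin{proposition}\label{boot}
For any $\kappa\in(0,1)$ there exists $L_1$ such that, in either model, every $\kappa$-good $L\ge L_1$ satisfies
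\[
\E\Big[L^{\kappa d_L(x,y)/10}\,\sup_\Lambda\tau_\Lambda(x,y)\Big]\le\frac{L^4}{(1+|x-y|)^2}\quad\text{for all }x,y\in\Z.
\]
The supremum is over finite unions of blocks. In the true model, $L_1$ depends only on $\kappa$, $\beta$, $b$ and $\|\rho\|_\infty$.
\end{proposition}

We expand along self-avoiding paths of blocks. A \emph{route} of length $m\ge1$ from $x$ to $y$ consists of distinct blocks $I_0\ni x,\ I_1,\dots,I_m\ni y$ and pairs $f_j=\langle y_{j-1},x_j\rangle\in I_{j-1}\times I_j$ for $1\le j\le m$. It is open if all the $f_j$ are open. For a route, put $X_0=|\partial I_0|$ and
\[
X_j=\sum_{u\in I_j}\ \sum_{u'\notin I_j\cup I_{j-1}}\one_{\{u\sim u'\}}\,\tau_{I_j}(x_j,u),\qquad1\le j<m.
\]
Note that edges leading back to $I_{j-1}$ are excluded from this sum.

\begin{lemma}\label{route}
If $x$ and $y$ lie in different blocks, then
\[
\sup_\Lambda\tau_\Lambda(x,y)\le\sum_{m\ge1}C^m\sum_{\substack{\text{\rm open routes}\\\text{\rm of length }m}}\ \prod_{j=0}^{m-1}X_j.
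\]
\end{lemma}

\begin{proof}
Let $I\subset\Lambda$ be the block of $x$. Let $e$ and $f$ range over the edges between $I$ and $\Lambda\setminus I$, with endpoints $e^-,f^-\in I$ and $e^+,f^+\notin I$. Two applications of the resolvent identity give
\[
G_\Lambda(x,y)=\sum_{e,f}G_I(x,e^-)\left[\one_{\{e=f\}}+G_\Lambda(e^+,f^-)\right]G_{\Lambda\setminus I}(f^+,y).
\]
Given $\xi$, the matrices $G_I$ and $G_{\Lambda\setminus I}$ are independent. So Lemma \ref{fm} (2) yields
\[
\tau_\Lambda(x,y)\le C\sum_e\tau_I(x,e^-)\sum_f\tau_{\Lambda\setminus I}(f^+,y).
\]
Iterate until the block of $y$ is reached. Each step removes the current block from $\Lambda$. Hence no block is visited twice, and the edges $e$ at $I_j$ never lead to $I_{j-1}$. In the first and the last block, use $\tau\le C$.
\end{proof}

For distinct blocks $I,I'$ with indices $j,j'$, put $\pi(I,I')=(j-j')^{-2}$. For $u\in I$, put $\varphi_{I'}(u)=1/\operatorname{dist}(u,I')$ if $|j-j'|=1$, and $\varphi_{I'}(u)=1/L$ otherwise. Here $\operatorname{dist}$ is Euclidean. Then
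\begin{equation}\label{phi}
p_{uu'}\le C\pi(I,I')\varphi_{I'}(u)\varphi_I(u')\quad(u\in I,\ u'\in I'),\qquad\sum_{u\in I}\varphi_{I'}(u)\le C\log L.
\end{equation}

\begin{lemma}\label{onestep}
Let $L$ be $\kappa$-good and large. Fix the blocks of a route and $1\le j<m$. There is a function $\chi_j$ on $I_j\times I_j$ such that
\[
\E\left[X_j^2\mid f_j,f_{j+1}\text{ \rm open}\right]^{1/2}\le\chi_j(x_j,y_j),\qquad\sum_{u,v\in I_j}\varphi_{I_{j-1}}(u)\varphi_{I_{j+1}}(v)\chi_j(u,v)\le L^{-\kappa/5}.
\]
\end{lemma}

\begin{proof}
Write $I=I_j$ and $I'=I_{j-1}$. We claim that for every block $I''\ne I,I'$,
\begin{equation}\label{avg}
\sum_{u,v\in I}\varphi_{I'}(u)\varphi_{I''}(v)\,\bt_I(u,v)\le CL^{-\kappa}\log^2L.
\end{equation}
Pairs with $|u-v|\ge L^{1-\kappa}$ are covered by the assumption on $L$. If $|u-v|<L^{1-\kappa}$, then one of $\varphi_{I'}(u)$ and $\varphi_{I''}(v)$ is at most $3/L$, because $I'\ne I''$. These pairs therefore have total weight at most $CL^{-\kappa}\log L$. Since $\bt_I\le C$, we obtain \eqref{avg}.

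Next, remove the conditioning from each term of $X_j$ with Lemma \ref{palm}. First remove $\langle u,u'\rangle$ and $f_{j+1}$, with $x_j$ as the first argument. Then remove $f_j$, with $x_j$ as the second argument. The outer endpoints of these pairs contribute nothing to $\bt_I$. Hence, by \eqref{phi},
\begin{align*}
\E\left[X_j\mid f_j,f_{j+1}\text{ open}\right]
&\le C\,\bt_I(x_j,y_j)+C\sum_{u\in I}\sum_{u'\notin I\cup I'}p_{uu'}\left[\bt_I(x_j,u)+\bt_I(x_j,y_j)\right]\\
&\le C\log L\Big[\bt_I(x_j,y_j)+\sum_{I''\ne I,I'}\pi(I,I'')\sum_{u\in I}\varphi_{I''}(u)\bt_I(x_j,u)\Big].
\end{align*}
Call the last expression $\omega(x_j,y_j)$. By \eqref{avg}, its sum against the weights $\varphi_{I_{j-1}}(x_j)\varphi_{I_{j+1}}(y_j)$ is at most $CL^{-\kappa}\log^4L$.

Finally, $X_j\le C|\partial I|$ and $(\E X^2)^2\le\E X\cdot\E X^3$ for any $X\ge0$. By \eqref{bdry} we may take $\chi_j=C\omega^{1/4}\log L$. The weights have total mass at most $C\log^2L$, so H\"older's inequality completes the proof.
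\end{proof}

\begin{proof}[Proof of Proposition \ref{boot}]
If $x$ and $y$ share a block, use $\tau\le C$. Otherwise apply Lemma \ref{route}, noting that $d_L(x,y)\le m$ whenever a route of length $m$ is open.

Fix a route and condition on it being open. The variable $X_j$ depends only on the pairs with an endpoint in $I_j$ and on the randomness inside the cells of $I_j$. So each of the underlying independent variables enters at most two of the $X_j$. Finner's generalization of H\"older's inequality \cite{F92} states that in this situation the mean of the product is at most the product of the $L^2$ norms.

We sum over the pairs $f_j$ using \eqref{phi} and Lemma \ref{onestep}. The two end blocks contribute at most $C\log^3L$. We then sum over $I_1,\dots,I_{m-1}$ using $\sum_{I'\ne I,I''}\pi(I,I')\pi(I',I'')\le C\pi(I,I'')$. The expectation in the proposition is therefore at most
\[
\log^3L\sum_{m\ge1}C^mL^{\kappa m/10}L^{-\kappa(m-1)/5}\,\pi(I_x,I_y)\le L\,\pi(I_x,I_y)
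\]
for large $L$, where $I_x$ and $I_y$ are the blocks of $x$ and $y$. Since $\pi(I_x,I_y)\le4L^2(1+|x-y|)^{-2}$, the proof is complete.
\end{proof}

\section{The estimates of the Green function}\label{sec-green}

Throughout this section $E>v_-$. Our aim is the following theorem.

\begin{theorem}\label{true}
There exists $\kappa>0$ such that the true model has arbitrarily large $\kappa$-good scales.
\end{theorem}

We deduce it in Section \ref{sec-ohm} from \eqref{res} and the corresponding statement for the absorbing model.

\begin{proposition}\label{abs}
There exists $\kappa_0>0$ such that all large multiples of $n_0$ are $\kappa_0$-good for the absorbing model.
\end{proposition}

\subsection{The absorbing model}\label{sec-abs}

Here we work in the absorbing model, with $I=[0,L)$ and $G=G_I$. Conservation of flux makes $G(u,\cdot)$ small at most terminals of active cells. The next two lemmas transfer this to the other sites.

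\begin{lemma}\label{near}
For all $w\in\Z$ and $r\ge1$, the following holds with probability at least $1-C\e^{-cr}$. The interval $[w,w+r]$ contains an active cell, and at most $Cr$ edges have an endpoint within graph distance $1$ of $[w,w+r]$.
\end{lemma}

\begin{proof}
The number of edges meeting $[w,w+r]$ is a sum of independent Bernoulli variables with mean at most $Cr$. Given these edges, if there are at most $Cr$ of them, the same is true of the number of further edges at their endpoints. Two applications of the Chernoff bound give the second assertion.

For the first, let $r$ be large and choose $j\ge c(m)r$ cells in $[w,w+r]$ at mutual distance at least $m$. For each of them, consider the event that no long edge joins its core to a site outside all the chosen cores. These events are independent, and each has probability at least some $p_0>0$ not depending on $m$. The number of edges between distinct chosen cores has mean at most $Cj/m^2$. Fix $m$ so that this is at most $p_0j/16$.

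With probability at least $1-C\e^{-cj}$, at least $p_0j/2$ of the events occur and there are at most $p_0j/8$ such edges. Then at least $p_0j/4$ of the chosen cells are isolated. Each isolated cell is active with probability $\varepsilon$, independently.
\end{proof}

\begin{lemma}\label{lower}
Let $[w,g]\subset I\cap\Z_\xi$, and let $D$ be the number of edges of $\xi$ with an endpoint within graph distance $1$ of $[w,g]$. Then $\E_\xi|G(w,g)|^{-1/2}\le C^D$.
\end{lemma}

\begin{proof}
Let $\Pi$ be a shortest path from $w$ to $g$ among those using only sites of $[w,g]$. It is an induced path. Within $I\cap\Z_\xi$, let $Y$ consist of $\Pi$ and its neighbours, let $Z$ be the complement of $Y$, and let $Y'$ be the set of sites of $Z$ adjacent to $Y$. Then $|Y\cup Y'|\le2D$. Condition on the potential outside $Y\cup Y'$. Write $G(w,g)=A/P$ by Cramer's rule, and put $P_0=\det K_Z$.

In the cofactor $A$, the coefficient of $\prod_{y\in Y\setminus\Pi}V_y$ is the corresponding cofactor of the matrix with $Y\setminus\Pi$ deleted. After this deletion $\Pi$ is a connected component, so the coefficient equals $\pm P_0$. Let $K_Z^\sharp$ be $K_Z$ with $V_y$ replaced by $-\ii$ for all $y\in Y'$, and put $P_0^\sharp=\det K_Z^\sharp$, which is almost surely non-zero. Then
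\[
\|A\|\ge\|P_0\|\ge2^{-|Y'|}|P_0^\sharp|.
\]

Now put $K^\sharp=(-\ii\one_Y)\oplus K_Z^\sharp$ and $W=K_{Y\cup Z}-K^\sharp$. The matrix $W$ is supported on $(Y\cup Y')^2$, and its trace norm is at most $\sum_{x,y}|W_{xy}|\le CD$. By \eqref{contr}, applied to the set $Y\cup Y'$,
\[
|P|=|P_0^\sharp|\,\big|\det\big(1+(K^\sharp)^{-1}W\big)\big|\le\e^{CD}|P_0^\sharp|\le C^D\|A\|.
\]
Applying \eqref{poly} to $A$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{abs}]
Fix $u\in I$. We first show that, for some $c_1\in(0,1)$,
\begin{equation}\label{sum}
\sum_{w\in I}\bt_I(u,w)\le CL^{1-c_1}.
\end{equation}
Let $g$ range over the terminals of active cells in $I$. Taking imaginary parts in $\langle\psi,K\psi\rangle$ with $\psi=G\delta_u$ gives $\sum_g|G(u,g)|^2=\im G(u,u)$. By H\"older's inequality and Lemma \ref{fm} (1),
\begin{equation}\label{ward}
\sum_g\big(\E_\xi|G(u,g)|^{2s}\big)^{1/2}\le L^{1/2}\big(L^{1-s}\,\E_\xi|G(u,u)|^s\big)^{1/2}\le CL^{1-s/2}.
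\end{equation}

Let $r=\lfloor c_2\log L\rfloor$. Suppose that $w\in\Z_\xi\cap[0,L-r)$ and that the event of Lemma \ref{near} occurs. Let $g\ge w$ be the first terminal of an active cell. Then $g\le w+r$ and $[w,g]\subset\Z_\xi$. Resample $V_w$ from its conditional law, obtaining $\widetilde V_w$ and a Green function $\widetilde G$ with the same law as $G$. We have
\[
G(u,g)-\widetilde G(u,g)=(\widetilde V_w-V_w)\,G(u,w)\,\widetilde G(w,g).
\]
Solve for $G(u,w)$ and apply H\"older's inequality with exponents $2,4,4$. Since $4s=1/2$, Lemma \ref{lower} and \eqref{dens} give
\[
\tau_I(u,w)\le C^{r}\big(\E_\xi|G(u,g)|^{2s}\big)^{1/2}.
\]
Each $g$ serves at most $r+1$ sites $w$. Choose $c_2$ so small that $(r+1)C^r\le L^{s/4}$. By \eqref{ward}, these sites contribute at most $CL^{1-s/4}$ to \eqref{sum}. The expected number of remaining sites of $I\cap\Z_\xi$ is at most $r+CL\e^{-cr}$, and each contributes at most $C$. This proves \eqref{sum}.

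Now let $\kappa_0=c_1/4$ and $v\in I$ with $v-u\ge L^{1-\kappa_0}$. For $t\in n_0\Z\cap(u,v]$, let $\mathcal{C}_t$ be the set of edges $e=\langle e^-,e^+\rangle$ in $[0,t)\times[t,L)$, and put
\[
S_t=\sum_{e\in\mathcal{C}_t}\left[\tau_I(u,e^-)+\tau_I(u,e^+)\right].
\]
Compare $G_I$ with $G_{[0,t)}\oplus G_{[t,L)}$ by Lemma \ref{fm} (3), once in each direction. This gives
\[
\tau_I(u,v)\le C\sum_{e\in\mathcal{C}_t}\tau_{[0,t)}(u,e^-)\le C|\mathcal{C}_t|\,S_t\le C|\mathcal{C}_t|^{3/2}S_t^{1/2}.
\]
By \eqref{bdry}, $\bt_I(u,v)\le C(\E S_t)^{1/2}\log^{3/2}L$. A pair $\langle w,w'\rangle$ crosses at most $|w-w'|$ of the cuts. So Lemma \ref{palm} and \eqref{sum} yield
\[
\sum_t\E S_t\le C\sum_{w\ne w'\in I}|w-w'|\,p_{ww'}\,\bt_I(u,w)\le CL^{1-c_1}\log L.
\]
There are at least $cL^{1-\kappa_0}$ values of $t$, so one of them has $\E S_t\le CL^{-3\kappa_0}\log L$. Hence $\bt_I(u,v)\le L^{-\kappa_0}$ for large $L$.
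\end{proof}

\subsection{Proof of Theorem \ref{true}}\label{sec-ohm}

In this subsection, cells and $\xi$ refer to the absorbing model. Let $L$ be a large multiple of $n_0$, and set
\[
\ell=L^{\lceil64/\delta\rceil},\qquad N=\ell^3,\qquad\Lambda=[0,N),\qquad m_0=\lceil100/\delta\rceil .
\]
We will show that $N$ is a good scale for the true model. Fix $u,v\in\Lambda$ with $|u-v|\ge N^{2/3}$. Their $L$-blocks $I_u$ and $I_v$ have indices differing by more than $\ell$.

\begin{lemma}\label{event}
There exist $k$ and $c>0$, not depending on $L,u,v$, such that with probability at least $1-N^{-c}$ the environment $\xi$ has the following properties.
\begin{itemize}
\item[(1)] There is a function $h$ on $\cB_L$ with $h(I_u)=0$, $h(I_v)=1$ and Dirichlet energy at most $\ell^{-\delta/2}$. In particular, $d_L(u,v)\ge\ell^{\delta/2}$.
\item[(2)] Every block within $\cB_L$-distance $2m_0k$ of $\Lambda$ has degree at most $\log^2L$ in $\cB_L$.
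\item[(3)] $\tau_\Lambda(x,y)\le N^{-12}$ for all $x,y\in\Lambda$ with $d_L(x,y)>k$.
\end{itemize}
\end{lemma}

\begin{proof}
Property (1) follows from \eqref{res} for $\cB_L$ and the Dirichlet principle. By Propositions \ref{boot} and \ref{abs} and Markov's inequality, (3) fails with probability at most $N^{14}L^{4-\kappa_0k/10}$. We fix $k$ so that this is at most $1/N$.

The expected number of self-avoiding paths in $\cB_L$ of length at most $2m_0k$ that start in $\Lambda$ is at most $CN$. Conditioning on such a path forces at most one edge at its last block. By the Chernoff bound, (2) fails with probability at most $CN\e^{-\log^2L}$.
\end{proof}

Until the end of Lemma \ref{ohm}, fix $\xi$ with these three properties, and assume that the cells containing $u$ and $v$ are not active. Let $\cA$ be the set of active cells in $\Lambda$. For $S\subset\cA$, define
\[
K^S=K_{\Lambda\cap\Z_\xi}-\ii\one_{\{u,v\}}-\sum_{J\in S}(\Sigma_J-\ii),\qquad\psi_S=(K^S)^{-1}\delta_u,
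\]
where $\Sigma_J-\ii$ acts on the two terminals of $J$. Thus the cells in $S$ have been restored, while the others still absorb. Given the $U_J$, the matrix $K^S$ is dissipative.

Let $\alpha_{S,J}\in\mathds{C}^2$ be the values of $\psi_S$ at the terminals of $J$. Taking imaginary parts in $\langle\psi_S,K^S\psi_S\rangle$ gives
\begin{equation}\label{flux}
T_S:=\im\psi_S(u)-|\psi_S(u)|^2=|\psi_S(v)|^2+\sum_{J\in\cA\setminus S}|\alpha_{S,J}|^2\in[0,1/4].
\end{equation}
By \eqref{sigma}, restoring all cells gives back the original operator with absorbers at $u$ and $v$ only:
\begin{equation}\label{final}
T_\cA=T:=\big|(H_\Lambda-E-\ii\one_{\{u,v\}})^{-1}(u,v)\big|^2.
\end{equation}
Put $\bT(S)=\E_\xi T_S$ and $\Phi(S,J)=\E_\xi|\alpha_{S,J}|^2$.

\begin{lemma}\label{drop}
For $S\subset\cA$ and $J\in\cA\setminus S$, we have $\bT(S)-\bT(S\cup\{J\})\ge c\,\Phi(S,J)^2$.
\end{lemma}

\begin{proof}
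Replace $U_J$ by $\zeta U_J$ in \eqref{cayley}, and let $z(\zeta)$ be the resulting value of $\psi_{S\cup\{J\}}(u)$. For $|\zeta|<1$ the matrix \eqref{cayley} has non-negative imaginary part, so $|z(\zeta)|\le1$ by \eqref{contr}. Being rational and bounded in the unit disc, $z$ is holomorphic on its closure. Since $K^S$ is symmetric,
\[
z(0)=\psi_S(u),\qquad z'(0)=2\ii\,\alpha_{S,J}^{\mathsf T}U_J\alpha_{S,J}.
\]
By the mean value property and Parseval's identity, the average of $\im z-|z|^2$ over the unit circle is at most $T_S-|z'(0)|^2$. By Proposition \ref{gadget} (2), this average has expectation $\bT(S\cup\{J\})$. Finally, $U_J$ is independent of $\alpha_{S,J}$, so Proposition \ref{gadget} (3) gives
\[
\E_\xi|z'(0)|^2\ge c\,\E_\xi|\alpha_{S,J}|^4\ge c\,\Phi(S,J)^2.\qedhere
\]
\end{proof}

Call two cells or sites \emph{close} if their blocks are at distance at most $k$ in $\cB_L$. The \emph{frontier} $\cF(S)$ is the set of cells in $\cA\setminus S$ that are close to $u$ or to a cell of $S$.

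\begin{lemma}\label{local}
If no cell of $S$ is close to $v$, then $\bT(S)\le\sum_{J\in\cF(S)}\Phi(S,J)+1/N$.
\end{lemma}

\begin{proof}
Let $K'=K_{\Lambda\cap\Z_\xi}-\ii\one_{\{v\}}$, with inverse $G'$. The function $\phi=K'\psi_S$ is supported on $u$ and the terminals of the cells in $S$. Its values are bounded as follows. Every off-diagonal entry of $K'$ has modulus at most $1$. At $u$ we have $\phi(u)=1+\ii\psi_S(u)$. At the terminals of $J\in S$ we have $\phi=(\Sigma_J-\ii)\alpha_{S,J}$. Under $\nu$, we have $\|M\|\le 2$ and $\Sigma_{12}=1/M_{11}$, so \eqref{transfer} gives $\|\Sigma_J\|\le C/|M_{11}|$. Since $M_{11}$ has no critical point on $\{M_{11}=0\}\subset\mathrm{SL}_2(\mathds{R})$, it follows that $\E_\xi\|\Sigma_J\|^s\le C$. Applying Lemma \ref{fm} (1) given the $U_J$, we conclude that $\E_\xi|\phi(w)|^s\le C$ for all $w$.

Let $y$ be either $v$ or a terminal of a cell in $\cA\setminus(S\cup\cF(S))$. No $w$ in the support of $\phi$ is close to $y$ or to $v$. By Lemma \ref{fm} (3) and Lemma \ref{event} (3),
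\[
\E_\xi|G'(w,y)|^s\le\tau_\Lambda(w,y)+C\tau_\Lambda(w,v)\le CN^{-12}.
\]
By \eqref{flux}, $|\psi_S(y)|\le1$. Since $\psi_S=G'\phi$, the Cauchy--Schwarz inequality gives
\[
\E_\xi|\psi_S(y)|^2\le\E_\xi|\psi_S(y)|^{s/2}\le\sum_w\big(\E_\xi|G'(w,y)|^s\big)^{1/2}\big(\E_\xi|\phi(w)|^s\big)^{1/2}\le CN^{-5}.
\]
Now sum over $y$ in \eqref{flux}.
\end{proof}

The resistance enters through the next lemma.

\begin{lemma}\label{ohm}
We have $\bT(\cA)\le C\ell^{-\delta/8}$.
\end{lemma}

\begin{proof}
For $J\in\cA$, let $w_J$ be $1/N$ plus the oscillation of $h$ on the ball of radius $2m_0k$ in $\cB_L$ around the block of $J$. The squared oscillation is at most $4m_0k$ times the energy of $h$ in that ball. By Lemma \ref{event} (2), each edge of $\cB_L$ lies in the balls of at most $L(\log L)^C$ cells. Hence, for large $L$,
\begin{equation}\label{weights}
\sum_{J\in\cA}w_J^2\le L^2\ell^{-\delta/2}.
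\end{equation}

Let $(\eta_J)_{J\in\cA}$ be new independent exponential variables of mean one. Define a growing set $S_t\subset\cA$, with $S_0=\varnothing$, by adding each cell $J$ a time $w_J\eta_J$ after it enters the frontier. Write $\mathbf{P}$ and $\mathbf{E}$ for the law of this process. It is a Markov chain that adds each $J\in\cF(S_t)$ at rate $1/w_J$. By Dynkin's formula, Lemma \ref{drop} and $0\le\bT\le1$,
\[
\mathbf{E}\int_0^\infty\sum_{J\in\cF(S_t)}\frac{\Phi(S_t,J)^2}{w_J}\,\dd t\le C.
\]
The expected time that $J$ spends in the frontier is at most $w_J$, so
\[
\mathbf{E}\int_0^\infty\sum_{J\in\cF(S_t)}w_J\,\dd t\le\sum_{J\in\cA}w_J^2.
\]
The Cauchy--Schwarz inequality and \eqref{weights} now give
\begin{equation}\label{cs}
\mathbf{E}\int_0^\infty\sum_{J\in\cF(S_t)}\Phi(S_t,J)\,\dd t\le CL\ell^{-\delta/4}.
\end{equation}

Let $\sigma\in(0,\infty]$ be the first time at which $S_t$ contains a cell close to $v$, and put $\theta=\ell^{-\delta/16}$. We claim that
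\begin{equation}\label{slow}
\mathbf{P}[\sigma\ge\theta]\ge1/2.
\end{equation}
Call $J$ \emph{quick} if $\eta_J<\theta$. A \emph{chain} is a sequence of distinct cells of $\cA$ in which consecutive cells are close. Each cell is close to at most $L^2\le\ell^{\delta/32}$ cells. So the probability that some chain consists of $m_0$ quick cells is at most
\[
N(L^2\theta)^{m_0}\le\ell^{3-\delta m_0/32}\le1/2.
\]
Suppose that there is no such chain and that $\sigma<\infty$. Tracing the growth backwards gives a chain $J_1,\dots,J_j$, with $J_1$ close to $u$ and $J_j$ close to $v$, such that $\sigma=\sum_iw_{J_i}\eta_{J_i}$. Since $d_L(u,v)\ge\ell^{\delta/2}$, we have $j\ge m_0$.

Split the chain into consecutive groups, each of between $m_0$ and $2m_0-1$ cells. Write $1=h(I_v)-h(I_u)$ as a telescoping sum with one increment per group, using as intermediate points the last cells of all groups but the final one. Each group contains a cell $J$ that is not quick. The increment of that group is at most $w_J\le w_J\eta_J/\theta$, because both its endpoints lie in the ball that defines $w_J$. Therefore $1\le\sigma/\theta$, which proves \eqref{slow}.

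By Lemma \ref{drop}, $\bT(S)\ge\bT(\cA)$ for every $S$. So by Lemma \ref{local}, the integrand in \eqref{cs} is at least $\bT(\cA)-1/N$ for all $t<\sigma$. Together with \eqref{slow} and $L\le\ell^{\delta/64}$, this gives
\[
\bT(\cA)\le N^{-1}+C\theta^{-1}L\ell^{-\delta/4}\le C\ell^{-\delta/8}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{true}]
The variable $T\le1$ in \eqref{final} depends only on the graph and on $V$. Given these, the cells containing $u$ and $v$ are both inactive with probability at least $1/4$. By Lemmas \ref{event} and \ref{ohm},
\[
\E T\le4\big(N^{-c}+C\ell^{-\delta/8}\big).
\]
Now work in the true model. Remove the absorber at $v$ by Lemma \ref{fm} (3) with $x=u$, and then the absorber at $u$ by the same lemma with $x=v$. Each step costs a constant factor, so
\[
\E\big|(H_\Lambda-E)^{-1}(u,v)\big|^s\le C\,\E T^{s/2}\le C(\E T)^{s/2}\le N^{-\kappa}
\]
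for some $\kappa\in(0,1/3]$ and all large $L$. This holds whenever $|u-v|\ge N^{2/3}$, so $N$ is $\kappa$-good.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{walk}}\label{sec-proof}

We now work only with the true model, and show the energy in the notation.

\subsection{Low energies and the correlator}

The energies not covered by Section \ref{sec-green} are handled by the usual Lifshitz tail argument.

\begin{lemma}\label{edge}
The conclusion of Theorem \ref{true} also holds for $E\le v_-$.
\end{lemma}

\begin{proof}
Let $I=[0,L)$, $r=\lceil\log^2L\rceil$, and $u,v\in I$ with $|u-v|\ge L^{2/3}$. Divide $I$ into intervals with lengths between $r$ and $2r$. With probability at least $1-L^{-c}$, the following three things hold: each of these intervals contains a site with $V_x\ge v_-+c$; all degrees in $I$ are at most $r$; and $d(u,v)\ge L^{\delta/4}$. The last follows from \eqref{res}, since resistance is at most graph distance.

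On this event $c/r^2\le H_I-E\le Cr$. For the lower bound, keep only the nearest-neighbour edges inside each interval, and compare $\psi$ with its value at the distinguished site. Expanding the inverse in powers of $1-(H_I-E)/(Cr)$ gives
\[
|G_I(u,v;E)|\le Cr^2(1-c/r^3)^{d(u,v)}\le1/L.
\]
Off this event, use the Cauchy--Schwarz inequality and Lemma \ref{fm} (1).
\end{proof}

Let $\cQ_\Lambda$ be the correlator of $H_\Lambda$.

\begin{lemma}\label{corr}
For finite $\Lambda$ and any interval $\cW$, we have $\E_\xi\cQ_\Lambda(x,y;\cW)\le C\int_\cW\tau_\Lambda(x,y;E)\,\dd E$, where $C$ depends only on $\rho$.
\end{lemma}

\begin{proof}
We have $\cQ_\Lambda(x,y;\cW)=\sum_{\lambda\in\cW}|P_\lambda(x,y)|$, where $P_\lambda$ are the eigenprojections of $H_\Lambda$. By symmetry it suffices to bound the sum over those $\lambda$ with $P_\lambda(x,x)\ge P_\lambda(y,y)$ and $P_\lambda(x,x)>0$. By Cramer's rule,
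\begin{equation}\label{cramer}
G_\Lambda(x,x;E)=\frac1{V_x-g(E)},\qquad G_\Lambda(x,y;E)=\frac{\Gamma(E)}{V_x-g(E)},
\end{equation}
where the rational functions $g$ and $\Gamma$ do not depend on $V_x$. Comparing residues, each $\lambda$ under consideration satisfies
\[
g(\lambda)=V_x,\qquad P_\lambda(x,x)=1/|g'(\lambda)|,\qquad|\Gamma(\lambda)|=|P_\lambda(x,y)|/P_\lambda(x,x)\le1.
\]
So the sum is at most $\sum_{\lambda\in\cW:\,g(\lambda)=V_x}|\Gamma(\lambda)|^s/|g'(\lambda)|$. By a change of variables, its mean over $V_x$ equals $\int_\cW\rho(g(E))|\Gamma(E)|^s\dd E$. Where $\rho(g(E))\ne0$ we have $|g(E)|\le b$, and then $|\Gamma(E)|\le2b|G_\Lambda(x,y;E)|$ for every value of $V_x$. The lemma follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $E_0\in\mathds{R}$. By Theorem \ref{true} and Lemma \ref{edge}, there are $\kappa>0$ and a scale $L\ge\max(2,L_1(\kappa/2))$ that is $\kappa$-good at $E_0$. The resolvent identity, the Cauchy--Schwarz inequality and Lemma \ref{fm} (1) give
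\[
\big|\bt_{[0,L)}(u,v;E)-\bt_{[0,L)}(u,v;E_0)\big|\le CL|E-E_0|^s.
\]
Hence $L$ is $(\kappa/2)$-good for all $E$ in a bounded open interval $\cW_0\ni E_0$. Since $d(x,y)\le L(d_L(x,y)+1)$, Proposition \ref{boot} provides $c,C>0$ such that, with $\Lambda_j=[-jL,jL)$,
\[
\E\Big[\e^{c\,d(x,y)}\tau_{\Lambda_j}(x,y;E)\Big]\le C(1+|x-y|)^{-2}\quad\text{for all $j\ge1$ and }E\in\cW_0.
\]
By Lemma \ref{corr}, the same bound holds with $\cQ_{\Lambda_j}(x,y;\cW_0)$ in place of $\tau_{\Lambda_j}(x,y;E)$.

Finitely supported functions form a core for $H$, so $H_{\Lambda_j}\to H$ in the strong resolvent sense. The correlator is the total variation of a spectral measure, which is lower semicontinuous on open sets. Thus $\cQ(x,y;\cW_0)\le\liminf_j\cQ_{\Lambda_j}(x,y;\cW_0)$, and Fatou's lemma gives \eqref{maineq} for $\cW_0$. Finitely many such intervals cover the closure of $\cW$, and $\cQ$ is subadditive in the interval. This proves \eqref{maineq}.

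Summing over $y$, we find that almost surely $\sum_y\e^{c_jd(x,y)}\cQ(x,y;[-j,j])<\infty$ for all $x\in\Z$ and $j\ge1$, with constants $c_j>0$. The choice $f(\lambda)=\e^{-\ii t\lambda}\one_\cW(\lambda)$ gives the bound on the time evolution. By the RAGE theorem (see \cite[Chapter 2]{AW15}), $H$ has no continuous spectrum. Finally, $|P_\lambda(x,y)|\le\cQ(x,y;[-j,j])$ for every eigenvalue $\lambda\in[-j,j]$. So the vectors $P_\lambda\delta_x$ decay exponentially in the graph distance, and the Gram--Schmidt procedure in each eigenspace gives the required basis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{walk}]
For $\lambda>0$, put $G_\Lambda(\lambda)=((-\Delta)_\Lambda-\lambda\m)^{-1}$. This is the Green function of the true model with potential $V=-\lambda\m$ at the energy $E=0>v_-$. So Theorem \ref{true} applies for each $\lambda>0$. For $\lambda$ in a compact subset of $(0,\infty)$, the quantities $b$ and $\|\rho\|_\infty$ are uniformly bounded, so $L_1$ may be chosen uniformly. As above, the resolvent identity shows that $\E|G_{[0,L)}(u,v;\lambda)|^s$ is continuous in $\lambda$. Hence the bound of Proposition \ref{boot} holds uniformly in a neighbourhood of each $\lambda_0>0$.

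We have $G_\Lambda(\lambda)=\m^{-1/2}(H^{\m}_\Lambda-\lambda)^{-1}\m^{-1/2}$. So the residues of $G_\Lambda(x,y;\cdot)$ are the entries of the eigenprojections of $H^{\m}_\Lambda$, up to factors bounded above and below in modulus. Formula \eqref{cramer} holds with the denominator $\lambda(g(\lambda)-\m_x)$, where $g$ and $\Gamma$ do not depend on $\m_x$. The proof of Lemma \ref{corr} then applies with $\m_x$ in place of $V_x$, since $\lambda$ is bounded above and below on $\cW$.

The rest of the proof of Theorem \ref{main} is unchanged, as $H^{\m}$ is also essentially self-adjoint on finitely supported functions \cite{KL12}. It covers the whole spectrum, because $H^{\m}\ge0$ and $0$ is not an eigenvalue on an infinite connected graph.
\end{proof}

\end{document}
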